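\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks[2]

\begin{document}

\title[Sums of any number of random permutation matrices]{Circular and oriented Kesten--McKay laws for the sum of any number of random permutation matrices}
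\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S_n^d$ be the sum of $d$ independent uniform $n\times n$ permutation matrices. We show that for an arbitrary sequence $d=d(n)\ge2$, the empirical spectral distribution of $S_n^d/\sqrt d$ is asymptotic, in probability, to the rescaled oriented Kesten--McKay law with parameter $d$. Hence the circular law holds if and only if $d\to\infty$. The convergence is almost sure when $d\ge(\log n)^{2+\eps}$. For fixed $d$ we allow arbitrary nonzero complex weights, and we prove a polynomial lower bound on the smallest singular value of the shifted matrix.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{empirical spectral distribution} (ESD) of an $n\times n$ matrix $M$ with eigenvalues $\lambda_1,\dots,\lambda_n$ is $L_M:=\frac1n\sum_i\delta_{\lambda_i}$. For random probability measures $\nu_n,\nu_n'$ on $\C$, we write $\nu_n-\nu_n'\to0$ weakly in probability (or almost surely) when $\int f\,d\nu_n-\int f\,d\nu_n'\to0$ in that sense for all bounded continuous $f$.

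Let $\pi_1,\pi_2,\dots$ be independent uniform permutations of $[n]=\{1,\dots,n\}$, and put
\[
P_\ell(i,j):=\mathbb I(\pi_\ell(i)=j),\qquad S_n^d:=P_1+\dots+P_d .
\]
For $d\ge2$, the \emph{rescaled oriented Kesten--McKay law} $\mu_d$ is the probability measure with density
\[
\frac{d(d-1)}{\pi\,(d-|z|^2)^2}\,\mathbb I(|z|\le1).
\]
It is the Brown measure of $(u_1+\dots+u_d)/\sqrt d$, where the $u_\ell$ are free Haar unitaries \cite[Example 5.5]{HL}. As $d\to\infty$ it tends to the \emph{circular law}, the uniform distribution on the unit disk. Our main result puts no condition on the growth of $d$.

\begin{thm}\label{thm:main}
Let $d=d(n)\ge2$ be any sequence of integers.
\begin{enumerate}
\item[(a)] $L_{S_n^d/\sqrt d}-\mu_{d}\to0$ weakly in probability. In particular, the ESD of $S_n^d/\sqrt d$ converges to the circular law in probability if and only if $d\to\infty$.
\item[(b)] If $d\ge(\log n)^{2+\eps}$ for some fixed $\eps>0$, then the ESD converges to the circular law almost surely, however the matrices of different sizes are coupled.
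\end{enumerate}
\end{thm}

For fixed $d$ the same proof handles weights.

\begin{thm}\label{thm:weights}
Fix $d\ge2$ and $a_1,\dots,a_d\in\C\setminus\{0\}$. The ESD of $\sum_\ell a_\ell P_\ell$ converges weakly, in probability, to the Brown measure of $\sum_\ell a_\ell u_\ell$.
\end{thm}

\begin{rmk}
We expect (b) to extend to all $d\ge2$, with $\mu_d$ in place of the circular law, but we do not prove this. For smaller $d$ our failure probability, given in Theorem \ref{thm:ssv}, is not summable.
\end{rmk}

\subsection{Background: ESDs of regular digraphs}
The circular law for i.i.d.\ entries was proved in full by Tao and Vu \cite{TV}; see \cite{BC} for its history and for the oriented Kesten--McKay conjecture. Basak and Dembo \cite{BD} obtained the limit $\mu_d$ for sums of Haar unitary or orthogonal matrices.

Basak, Cook and Zeitouni \cite{BCZ} proved the circular law for $S_n^d$, in probability, when
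\[
\log^{12}n/(\log\log n)^4\le d=O(n).
\]
They left open the case of arbitrary $d\to\infty$, the case of fixed $d$, and almost sure convergence. Theorem \ref{thm:main} removes both of their bounds on $d$, and gives almost sure convergence on a range that contains theirs.

More was known for the \emph{uniform} random $d$-regular digraph. There the circular law for $d\to\infty$, $d\le n/2$, is due to Cook \cite{Cook} and to Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef \cite{L1,L2}. As noted in \cite{BCZ}, no contiguity result with growing $d$ is available to pass between the two models. For fixed $d\ge3$, Adhikari and Dembo \cite{AD} reduced the oriented Kesten--McKay conjecture to a bound on the smallest singular value. He and Huang \cite{HH} recently proved the conjecture for all fixed $d\ge2$, in probability. For fixed $d\ge3$ the uniform model is contiguous to $S_n^d$ conditioned to be simple \cite{Jan,MRRW}, so that case of Theorem \ref{thm:main}(a) should be regarded as essentially theirs.

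The proof in \cite{HH} is partly arithmetic. It uses finite fields, and bounds the smallest singular value below by $e^{-o(n)}$ at Gaussian rational shifts. Our Theorem \ref{thm:ssv} gives the bound $n^{-C}$ for fixed $d$, at complex shifts and for complex weights, and it remains effective as $d$ grows.

Several ingredients come from earlier work.
\begin{itemize}
\item Counting colorings of a random regular graph gives entropy inequalities, as in Bowen \cite{Bow}; Backhausz and Szegedy \cite{BS} applied them to almost eigenvectors. He and Huang \cite{HH} use expansion and such an inequality to exclude large level sets of a single almost null vector. They also use reversal of transpositions and, for $d=2$, the polynomial method of \cite{CGTV}.
\item Expansion is used to spread out null vectors in \cite{L1,SSS}, and two rows are resampled in \cite{BCZ,L1}.
\end{itemize}
The main new steps are a joint anti-concentration bound for a left and a right almost null vector (Proposition \ref{prop:joint}), and the argument of Section \ref{sec:dense}, which needs no structure theory for null vectors.

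\subsection{Outline of the paper}
Section \ref{sec:outline} states three estimates on singular values. The first is proved in Sections \ref{sec:structure} and \ref{sec:ssv}, the second in Section \ref{sec:dense}, and the third in Section \ref{sec:moderate}. Section \ref{sec:proof} deduces Theorems \ref{thm:main} and \ref{thm:weights}.

\subsection{Notational conventions}
We assume throughout that $n$ is large. The letters $c,C$ denote positive constants, which are absolute in Sections \ref{sec:structure} and \ref{sec:ssv}. Singular values are ordered $s_1\ge\dots\ge s_n$. We write $\|\cdot\|$ for the Euclidean and operator norms, $\un$ for the all-ones vector, and $Q$ for the orthogonal projection onto $\un^\perp$. For $w\in\C$, the point $\fl w\in\Z[\ii]$ is obtained by rounding down the real and imaginary parts; on vectors this acts coordinatewise. Disks are closed. Shannon entropy and mutual information are denoted by $H$ and $I$. We use the method of types and the inequalities of Gibbs, Fano and Pinsker as in \cite{CT}.

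\section{Preliminaries and proof outline}\label{sec:outline}

\subsection{Proof overview}
After scaling, both theorems concern $A=\sum_{\ell\le d}a_\ell P_\ell$ with $\sum|a_\ell|^2=1$, in one of two settings:
\begin{itemize}
\item[(E)] $d=d(n)$ is arbitrary and $a_\ell=d^{-1/2}$;
\item[(W)] $d$ and the nonzero weights $a_\ell$ are fixed.
\end{itemize}
Let $B:=A-\E A=QAQ$. Both matrices preserve $\C\un$ and $\un^\perp$, and they agree on $\un^\perp$. Put
\[
\mathsf x:=\sum_\ell a_\ell u_\ell,\qquad U(z):=\tr\log|\mathsf x-z|,
\]
where $\tr$ is the tracial state. The Brown measure of $\mathsf x$ is $\frac1{2\pi}\Delta U$, and it is supported in the unit disk \cite{HL}. Following Girko's method, we compare $U$ with $\frac1n\log|\det(B-z)|$. Set
\[
\tau:=\exp(-\log^5n),\qquad D_M(z):=\sum_{j}\log_+\frac{\tau}{s_j(M-z)} .
\]
Then
\begin{equation}\label{eq:split}
\log|\det(B-z)|=\sum_j\log\max\{s_j(B-z),\tau\}-D_B(z),
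\end{equation}
and $0\le D_B(z)\le D_A(z)$ when $|z|\ge\tau$. We bound $D_A$ in two overlapping ranges of $d$, and evaluate the sum in \eqref{eq:split} for all $d$.

\subsection{Control on the smallest singular value}

\begin{thm}\label{thm:ssv}
Let $n$ exceed an absolute constant and let $3\le k\le\Lambda\le\log^4n$. Suppose $a_1,\dots,a_k\in\C$ satisfy $\Lambda^{-1}<|a_\ell|<\Lambda$ and $|\sum_\ell a_\ell|>\Lambda^{-1}$. Then $M:=\sum_{\ell\le k}a_\ell P_\ell$ satisfies
\[
\P\big(s_n(M)\le n^{-200\log\Lambda}\big)\le(\log n)^{-1/3}.
\]
\end{thm}

This covers shifts. If $P_0$ is a further independent uniform permutation matrix, then
\begin{equation}\label{eq:shift}
(A-z)P_0=\sum_{\ell\le d}a_\ell P_\ell P_0-zP_0
\end{equation}
is a weighted sum of $d+1$ independent uniform permutation matrices. The condition $k\ge3$ is needed, since $P_1+P_2$ is singular with probability tending to one.

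For the proof we show that a random transposition usually multiplies $|\det M|$ by at least $n^{-99\log\Lambda}\|M^{-1}\|$. The same holds for the reverse transposition, so $\|M^{-1}\|$ cannot be large.

\begin{rmk}
By contiguity, for fixed $d\ge3$ and every fixed $w\ne d$, the adjacency matrix of the uniform $d$-regular digraph shifted by $w$ has smallest singular value at least $n^{-C(d,w)}$ with probability tending to one. This verifies the hypothesis of \cite[Theorem 1.2(a)]{AD}.
\end{rmk}

\subsection{Control on the very small singular values for large $d$}

\begin{thm}\label{thm:dense}
Fix $\eps\in(0,1]$ and $R\ge1$. In setting (E) with $d\ge(\log n)^{2+\eps}$,
\[
\E\,\mathrm{Area}\big\{|z|\le R:\ D_A(z)>n(\log n)^{-\eps/3}\big\}\le Cn^{-2}.
\]
\end{thm}

Here we resample two rows and find a subspace of small dimension that carries all the large directions of $(A-w)^{-1}$, simultaneously for all $w$ in a small disk. Averaging over the boundary of that disk then bounds $D_A$.

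\subsection{Control on the remaining singular values}

\begin{thm}\label{thm:moderate}
Fix $R\ge1$. In both settings, for each $z$ with $R^{-1}\le|z|\le R$,
\[
\P\Big(\Big|\frac1n\sum_j\log\max\{s_j(B-z),\tau\}-U(z)\Big|>n^{-1/50}\Big)\le e^{-\sqrt n}.
\]
\end{thm}

We will use a standard consequence of Azuma's inequality, obtained by revealing the values $\pi_\ell(i)$ one at a time. If $f(\pi_1,\dots,\pi_d)$ changes by at most $b_\ell$ when $\pi_\ell$ is composed with a transposition, then
\begin{equation}\label{eq:azuma}
\P(|f-\E f|\ge t)\le2\exp\Big(-\frac{t^2}{2n\sum_\ell b_\ell^2}\Big).
\end{equation}

\section{Structure of almost null vectors}\label{sec:structure}

In this section and the next, $M,k,\Lambda$ are as in Theorem \ref{thm:ssv}, and $\theta:=\log\Lambda\in[1,4\log\log n]$. The transpose $M^\T$ has the same form, with $\pi_\ell^{-1}$ in place of $\pi_\ell$. Every statement about $M$ therefore has a counterpart for $M^\T$.

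\subsection{Expansion}
Join row $i$ to column $\pi_\ell(i)$ for each $\ell\le k$. For a set $J$ of columns, let $\partial J$ be the set of rows joined to $J$ by exactly one edge. Let $c_0$ be a small absolute constant and $m_0:=\fl{c_0n/k}$.

\begin{lem}[Expansion]\label{lem:exp}
With probability $1-n^{-c}$ the following hold.
\begin{enumerate}
\item[(i)] $|\partial J|\ge0.3k|J|$ whenever $|J|\le m_0$.
\item[(ii)] The union $\cR$ of the sets $\partial J$ with $|J|\le m_0$ and $|\partial J|\le2$ has size at most $\sqrt n$.
\item[(iii)] Every $h:[n]\to\R$ with mean $\bar h$ satisfies
\[
\sum_j|h(j)-\bar h|\le20\sum_i\sum_{\ell=2,3}|h(\pi_\ell(i))-h(\pi_1(i))|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $|J|=s$ and reveal the $ks$ edges at $J$ one by one. Each lands on a row already hit with conditional probability at most $2ks/n$. If this happens $b$ times, then $|\partial J|\ge ks-2b$. So $J$ fails with probability at most
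\[
2^{ks}(2ks/n)^{0.35ks}\le u^{0.35ks},\qquad u:=16ks/n.
\]
There are at most $(16ek/u)^s\le6^{ks}u^{-s}$ sets of size $s$, and $0.35k-1\ge k/60$. For small $c_0$ the total probability is at most $\sum_{1\le s\le m_0}(16ks/n)^{ks/120}\le n^{-c}$.

(ii) Call a column \emph{cyclic} if it lies on a cycle of length $2$ or $4$. The expected number of such columns is $O(k^4)$. By Markov's inequality it suffices to show that each row of $\cR$ is within distance $3$ of a cyclic column.

By (i), $|\partial J|\le2$ forces $|J|\le2$. Let $i\in\partial J$ be adjacent to $j\in J$, and suppose $j$ is not cyclic. Then $j$ has $k\ge3$ distinct neighbors, so $J=\{j,j'\}$ and $j,j'$ share exactly one row. If $j'$ were not cyclic either, we would have $|\partial J|\ge4$.

(iii) The permutations $\pi_2\pi_1^{-1}$ and $\pi_3\pi_1^{-1}$ are independent and uniform. By Friedman's theorem \cite{Fri}, the $4$-regular multigraph they generate has second eigenvalue at most $3.9$, with probability $1-n^{-c}$. Then at least $|J|(n-|J|)/(10n)$ edges leave each vertex set $J$. Integrate this bound over the level sets of $h$.
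\end{proof}

\begin{dfn}
A vector $x\ne0$ is \emph{almost null} for $M$ if $|(Mx)_i|\le n^{-50\theta}\|x\|_\infty$ for all rows $i$ outside a set $E$ with $|E|\le2$ and $E\cap\cR=\emptyset$. Its \emph{scale} $t(x)$ is the $(m_0+1)$-th largest of the numbers $|x_j|$. We put $t(0)=0$.
\end{dfn}

\begin{lem}[Almost null vectors are spread]\label{lem:spread}
Let $\beta:=c_1/\theta$, with $c_1$ a small absolute constant. With probability $1-n^{-c}$, every almost null vector $x$, with $t=t(x)$, satisfies:
\begin{enumerate}
\item[(i)] $t\ge n^{-44\theta}\|x\|_\infty$, and hence $|(Mx)_i|\le n^{-6}t$ for $i\notin E$;
\item[(ii)] $\#\{j:|x_j|\ge Kt\}\le2m_0K^{-1/(50\theta)}$ for all $K\ge\Lambda^4$;
\item[(iii)] every disk of radius $\Lambda^{-10}t$ misses at least $\beta n$ coordinates of $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Work on the event of Lemma \ref{lem:exp}, and let $J_r:=\{j:|x_j|\ge r\}$. Suppose $r\ge n^{-45\theta}\|x\|_\infty$ and $|J_r|\le m_0$. For $i\in\partial J_r\setminus E$, one term of $(Mx)_i$ has modulus at least $r/\Lambda$, while $|(Mx)_i|\le r/(2\Lambda)$. So row $i$ has a neighbor $j\notin J_r$ with $|x_j|\ge r\Lambda^{-4}$.

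We have $|\partial J_r\setminus E|\ge|\partial J_r|/3$. This is clear if $|\partial J_r|\ge3$, and otherwise $\partial J_r\subset\cR$. Each column has at most $k$ neighbors, so
\[
|J_{r\Lambda^{-4}}|\ge1.1\,|J_r|.
\]
Starting from $r=\|x\|_\infty$, the size exceeds $m_0$ within $11\log n$ steps. This proves (i). The same inequality gives $|J_{\Lambda^{4p}t}|\le1.1^{1-p}m_0$ for integers $p\ge1$, which proves (ii).

For (iii) we first show that
\begin{equation}\label{eq:weakspread}
\text{every disk of radius $r:=\Lambda^{-4}t$ misses more than $m_0$ coordinates of $x$.}
\end{equation}
Suppose the disk centered at $\lambda$ does not. It contains one of the $m_0+1$ largest coordinates, so $|\lambda|\ge t-r$. As $km_0+2<n$, some row outside $E$ has all its neighbors' coordinates in the disk. That row gives $|\lambda|/\Lambda\le k\Lambda r+n^{-6}t$, whence $|\lambda|\le t/2$. This is a contradiction.

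Let $\mathcal N$ be the set of $\xi\in\Z[\ii]^n$ such that $\|\xi\|_\infty\le\Lambda^{311}$, all but at most $\beta n$ coordinates of $\xi$ are equal, and every disk of radius $\Lambda^6/2$ misses at least $m_0/2$ coordinates. For small $c_1$ we have $|\mathcal N|\le e^{c_0n/200}$. We claim that, with probability $1-e^{-cn}$,
\begin{equation}\label{eq:net}
\#\{i:|(M\xi)_i|>4\Lambda^2\}\ge c_0n/32\qquad\text{for all }\xi\in\mathcal N.
\end{equation}

Fix $\xi\in\mathcal N$. Let $W=\sum_\ell a_\ell V_\ell$ and $W'=\sum_\ell a_\ell V'_\ell$, where all the $V_\ell,V_\ell'$ are independent samples from the empirical law of $\xi$. With probability at least $1-(1-m_0/2n)^k\ge c_0/4$, some $\ell$ has $|a_\ell(V_\ell-V_\ell')|>\Lambda^5/2$. Exchanging the first such pair preserves the joint law, so $\P(|W-W'|>\Lambda^5/2)\ge c_0/8$. Hence $\P(|W|>4\Lambda^2)\ge c_0/16$.

If the variables $\xi_{\pi_\ell(i)}$ were all independent, Chernoff's bound would show that $\xi$ violates \eqref{eq:net} with probability at most $e^{-c_0n/128}$. Their true law is that of independent samples conditioned to have the correct empirical law for each $\ell$. Since $\xi$ takes at most $\Lambda^C$ values, this conditioning event has probability at least $(n+1)^{-k\Lambda^C}=e^{-o(n)}$. A union bound proves the claim.

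Now suppose the disk of radius $\rho:=\Lambda^{-10}t$ centered at $\lambda$ violates (iii). Then $|\lambda|\le t+\rho$. By (ii), the set $J:=J_{\Lambda^{300}t}$ has at most $m_0/100$ elements. Put $\xi_j=\fl{\lambda/\rho}$ if $j\in J$ or $x_j$ lies in the disk, and $\xi_j=\fl{x_j/\rho}$ otherwise. Then $|\xi_j-x_j/\rho|\le3$ off $J$, so $\xi\in\mathcal N$ by \eqref{eq:weakspread}. But $|(M\xi)_i|\le4\Lambda^2$ for all except $k|J|+2<c_0n/32$ rows, contradicting \eqref{eq:net}.
\end{proof}

\subsection{A two-sided entropy inequality}
Let $\cA:=\{w\in\Z[\ii]:|w|\le n^{1/40}\}$ and $Z:=\sum_{\ell\ge4}a_\ell P_\ell$, with $Z=0$ if $k=3$. Fix the permutations and $\xi,\upsilon\in\cA^n$. Choose a row $\mathbf i$ and a column $\mathbf j$ uniformly, and for $\ell=1,2,3$ define
\begin{align*}
X_\ell&=\xi_{\pi_\ell(\mathbf i)},& Y&=\upsilon_{\mathbf i},&\Phi&=\fl{(Z\xi)_{\mathbf i}},\\
Y_\ell&=\upsilon_{\pi_\ell^{-1}(\mathbf j)},& X&=\xi_{\mathbf j},&\Psi&=\fl{(Z^\T\upsilon)_{\mathbf j}}.
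\end{align*}
Entropies, probabilities and expectations of these variables refer only to $\mathbf i$ and $\mathbf j$. The pairs $(X_\ell,Y)$ and $(X,Y_\ell)$ have the same law. Write $I_\ell:=I(X_\ell;Y)$.

\begin{lem}[Entropy inequality]\label{lem:entropy}
With probability at least $1-e^{-n^{1/3}}$, all $\xi,\upsilon\in\cA^n$ satisfy
\begin{equation}\label{eq:two}
H(X_1,X_2,X_3\mid Y,\Phi)+H(Y_1,Y_2,Y_3\mid X,\Psi)\ge2H(X)+2H(Y)-\sum_{\ell=1}^3I_\ell-n^{-1/2}.
\end{equation}
In particular, taking $\upsilon=0$,
\begin{equation}\label{eq:one}
H(X_1,X_2,X_3\mid\Phi)\ge2H(X)-n^{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
Condition on $\pi_4,\dots,\pi_k$. The tuples $(X_1,X_2,X_3,Y,\Phi)$ and $(Y_1,Y_2,Y_3,X,\Psi)$ range over sets of size $O(\Lambda^4n^{1/4})$. So there are at most $e^{n^{1/3}}$ possibilities for their pair of laws. Fix a pair that violates \eqref{eq:two}.

There are at most $e^{n(H(X)+H(Y))}$ choices of $(\xi,\upsilon)$ with these marginals. Each determines $(Y,\Phi)$ on every row and $(X,\Psi)$ on every column. There are then at most $e^{nH(X_1,X_2,X_3\mid Y,\Phi)}$ ways to assign the values $X_\ell$ to the rows, and at most $e^{nH(Y_1,Y_2,Y_3\mid X,\Psi)}$ ways to assign the values $Y_\ell$ to the columns.

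Given these assignments, $\pi_\ell$ must send each row labeled $(X_\ell,Y)$ to a column with the same label $(X,Y_\ell)$. The probability of this is zero or the reciprocal of a multinomial coefficient, so it is at most $(n+1)^{|\cA|^2}e^{-nH(X_\ell,Y)}$. Since $H(X_\ell,Y)=H(X)+H(Y)-I_\ell$, the fixed pair of laws occurs with probability at most $(n+1)^{3|\cA|^2}e^{-\sqrt n}$. Now sum over the pairs.
\end{proof}

From now on we work on the event $\Omega$ that Lemmas \ref{lem:exp}, \ref{lem:spread} and \ref{lem:entropy} hold for both $M$ and $M^\T$. It has probability $1-n^{-c}$.

\subsection{Discretization}
Let $x$ be zero or almost null, with $t(x)\le1$. Let $x'$ be obtained by setting to zero the coordinates of modulus at least $n^{1/100}$; we call these \emph{truncated}. Put $\eps_n:=e^{-\sqrt{\log n}}$. By Lemma \ref{lem:spread}(ii), the truncated coordinates have density at most $\eps_n$. So do the rows that lie in $E$ or are adjacent to a truncated coordinate.

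For $n^{-1/100}\le\delta\le1$ and $|\omega|\le2$, consider
\begin{equation}\label{eq:disc}
\xi=\fl{(x'+\omega\un)/\delta}\in\cA^n,\qquad\zeta:=\frac\omega\delta\sum_\ell a_\ell .
\end{equation}
Each rounding error is at most $\sqrt2$. By Lemma \ref{lem:spread}(i),
\begin{equation}\label{eq:rel}
|a_1X_1+a_2X_2+a_3X_3+\Phi-\zeta|\le2\Lambda^2\qquad\text{with probability at least }1-\eps_n.
\end{equation}
On this event each $X_\ell$ is within $2\Lambda^3$ of a function $\widehat X_\ell$ of $\Phi$ and the other two variables.

\begin{lem}[Almost null vectors have large entropy]\label{lem:large}
If $x$ is almost null and $t(x)=1$, then $\delta$ and $\omega$ in \eqref{eq:disc} can be chosen so that $H(X)\ge(\log n)^{9/10}$.
\end{lem}

\begin{proof}
Let $b:=\lceil\log^{100}n\rceil$ and $s_0:=\fl{\log n/(100\log b)}$. For $0\le s\le s_0$, let $\xi^s$ be the vector \eqref{eq:disc} with $\delta=b^{-s}$, and let $H_s$ be the entropy of its empirical law. Note that $\xi^{s-1}=\fl{\xi^s/b}$.

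Call $j$ \emph{borderline at level $s\ge1$} if the real or imaginary part of $b^s(x_j'+\omega)$ is within $5\Lambda^3$ of $b\Z$. For $\omega$ uniform in the unit square, this has probability at most $20\Lambda^3/b$. We may therefore fix $\omega$ so that at every level the borderline indices have density at most $\log^{-80}n$.

Fix $1\le s\le s_0$, take $\xi=\xi^s$, and let $\{p,q,\ell\}=\{1,2,3\}$. If \eqref{eq:rel} holds and $\pi_\ell(\mathbf i)$ is not borderline, then $\fl{X_\ell/b}=\fl{\widehat X_\ell/b}$. Fano's inequality gives
\[
H(X_\ell\mid X_p,X_q,\Phi)\le H_s-H_{s-1}+\log^{-70}n .
\]
Together with \eqref{eq:one}, this yields
\[
2H_s-H(X_p,X_q\mid\Phi)\le\gamma:=H_s-H_{s-1}+2\log^{-70}n.
\]
The left side is the relative entropy of the law of $(X_p,X_q,\Phi)$ with respect to the product of its marginals. By Pinsker's inequality, the two laws are within $\sqrt{2\gamma}$ in $\ell^1$. For $v\in\C$ put $\varphi_\ell(v):=|\E\exp(\ii\re(va_\ell X_\ell))|$. Using \eqref{eq:rel} again,
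\begin{equation}\label{eq:char}
\varphi_\ell(v)\le\varphi_p(v)\varphi_q(v)+\sqrt{2\gamma}+2\Lambda^2|v|+2\eps_n .
\end{equation}

Let $X'$ be an independent copy of $X$. By Lemma \ref{lem:spread}(iii), $|a_1(X-X')|\ge r:=b\Lambda^{-11}/2$ with probability at least $\beta/2$. If $|w|\ge r$, the average of $\cos\re(vw)$ over the square $v\in[-4/r,4/r]^2$ is at most $1/2$. Hence some $v$ with $|v|\le6/r$ has $\varphi_1(v)^2\le1-\beta/4$.

All three functions are continuous and equal $1$ at the origin. So there is $v$ with $|v|\le6/r$ at which their minimum equals $1-\beta/8$. Label them so that $\varphi_p(v)\le\varphi_q(v)\le\varphi_\ell(v)$. Then \eqref{eq:char} gives
\[
\frac\beta{16}\le\frac\beta8\,\varphi_\ell(v)\le\sqrt{2\gamma}+\frac{24\Lambda^{13}}b+2\eps_n.
\]
It follows that $H_s-H_{s-1}\ge c\beta^2$. Summing over $s$, we get $H_{s_0}\ge c\log n/(\log\log n)^3$.
\end{proof}

\subsection{Joint anti-concentration}
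Put $\alpha:=(\log n)^{-4/5}$.

\begin{prop}\label{prop:joint}
On $\Omega$, let $x$ be zero or almost null for $M$, and let $y$ be zero or almost null for $M^\T$. Suppose they are not both zero, and put $t:=\max\{t(x),t(y)\}$. Then for every $\lambda\in\C$,
\[
\#\{i:\ |x_{\pi_1(i)}+y_i-\lambda|\le t/n\}\le\alpha n .
\]
\end{prop}

\begin{proof}
The statement is homogeneous and symmetric under transposition, so assume $t=t(x)=1$. Take $\delta,\omega,\xi$ from Lemma \ref{lem:large}, and let $\upsilon:=\fl{y'/\delta}$. Then \eqref{eq:rel} holds, as does its counterpart for $Y_1,Y_2,Y_3,\Psi$.

\emph{Step 1: the mutual information is small.} A disk of radius $2\Lambda^3$ contains $O(\Lambda^6)$ lattice points. By Fano's inequality, $H(X_3\mid X_1,X_2,\Phi)$ and $H(Y_2\mid Y_1,Y_3,\Psi)$ are at most $C\theta$. Therefore
\begin{align*}
H(X_1,X_2,X_3\mid Y,\Phi)&\le H(X_1\mid Y)+H(X_2\mid Y)+C\theta=2H(X)-I_1-I_2+C\theta,\\
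H(Y_1,Y_2,Y_3\mid X,\Psi)&\le H(Y_1\mid X)+H(Y_3\mid X)+C\theta=2H(Y)-I_1-I_3+C\theta.
\end{align*}
Comparing the sum with \eqref{eq:two} gives $I_1\le C\theta$.

\emph{Step 2: the information content is concentrated.} Let $h(w):=-\log\P(X=w)$, and let $N$ be the first $\ell\in\{1,2,3\}$ that maximizes $h(X_\ell)$. We describe $(X_1,X_2,X_3)$ by giving $N$, then the two variables other than $X_N$, and then $X_N$. Apply Gibbs' inequality to the second stage, and \eqref{eq:rel} with Fano's inequality to the third. This gives
\[
H(X_1,X_2,X_3\mid\Phi)\le\log3+\E\Big[\sum_\ell h(X_\ell)-\max_\ell h(X_\ell)\Big]+C\theta.
\]
Since $\E h(X_\ell)=H(X)$, inequality \eqref{eq:one} yields $\E\max_\ell h(X_\ell)\le H(X)+C\theta$. Hence $\E|h(X_\ell)-h(X_1)|\le C\theta$ for $\ell=2,3$. By Lemma \ref{lem:exp}(iii),
\[
\E|h(X)-H(X)|\le C\theta .
\]

\emph{Step 3: conclusion.} Let $F$ be the event that $|x_{\pi_1(\mathbf i)}+y_{\mathbf i}-\lambda|\le1/n$ and neither of these two coordinates is truncated. On $F$, the variable $X_1$ is within distance $3$ of $(\lambda+\omega)/\delta-Y$. Conditioning on $\mathbb I_F$ and using Gibbs' inequality on $F^c$, we get
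\[
H(X_1\mid Y)\le C+\E[h(X_1)\mathbb I_{F^c}].
\]
By Step 2, $I_1\ge\E[h(X_1)\mathbb I_F]-C\ge\P(F)H(X)-C\theta$. Step 1 and Lemma \ref{lem:large} now give $\P(F)\le C\theta(\log n)^{-9/10}$. Finally, $\P(F)+2\eps_n\le\alpha$.
\end{proof}

\section{Invertibility by transpositions}\label{sec:ssv}

\begin{proof}[Proof of Theorem \ref{thm:ssv}]
For each choice of the permutations, $\det M$ is a nonzero polynomial in $a_k$. After moving $a_k$ by less than $n^{-200\theta}$, we may assume that $M$ is always invertible. It then suffices to show that $\|M^{-1}\|\le n^{199\theta}$ with the stated probability.

Work on $\Omega$. Put $G:=M^{-1}$ and $g:=\|G\|\ge\Lambda^{-2}$. For rows $i,i'$ define
\[
x^{ii'}:=G(e_i-e_{i'}),\qquad y^{ii'}:=G^\T(e_{\pi_1(i)}-e_{\pi_1(i')}).
\]
By Lemma \ref{lem:exp}(ii), these are almost null for $M$ and $M^\T$ respectively, for all but $O(n^{3/2})$ pairs $(i,i')$. We claim that all but $\alpha n^2$ pairs satisfy
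\begin{equation}\label{eq:column}
\|x^{ii'}\|_\infty\ge n^{-52\theta}g .
\end{equation}
If $g\le n^{51\theta}$, this holds whenever $i\ne i'$, because $\|x^{ii'}\|_\infty\ge1/(k\Lambda)$. Otherwise take a unit vector $v$ with $\|M^\T v\|=1/g$. It is almost null for $M^\T$. By Proposition \ref{prop:joint} and Lemma \ref{lem:spread}(i), $|v_i-v_{i'}|\ge n^{-46\theta}$ for all but $\alpha n^2$ pairs. On the other hand,
\[
|v_i-v_{i'}|=|(M^\T v)^\T x^{ii'}|\le\sqrt n\,\|x^{ii'}\|_\infty/g .
\]
This proves the claim. Call $(i,i')$ \emph{typical} if \eqref{eq:column} holds and both vectors are almost null. At most $2\alpha n^2$ pairs are not typical.

Let $M^{ij}$ be obtained by replacing $\pi_1$ with $\pi_1\circ(i\,j)$, with $M^{ii}=M$. Then
\[
M^{ij}=M+a_1(e_i-e_j)(e_{\pi_1(j)}-e_{\pi_1(i)})^\T .
\]
Writing $\Gamma_{ij}:=G(\pi_1(i),j)$, the formula for a rank-one perturbation gives
\[
r_{ij}:=\frac{\det M^{ij}}{\det M}=1+a_1(\Gamma_{ij}+\Gamma_{ji}-\Gamma_{ii}-\Gamma_{jj}).
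\]
Subtracting two such identities removes $\Gamma_{jj}$:
\begin{equation}\label{eq:diff}
r_{ij}-r_{i'j}=a_1\big(x^{ii'}_{\pi_1(j)}+y^{ii'}_j-\Gamma_{ii}+\Gamma_{i'i'}\big).
\end{equation}

Call $(i,j)$ \emph{small} if $|r_{ij}|\le n^{-99\theta}g$, and let $pn^2$ be the number of small pairs. Suppose $(i,i')$ is typical and both $(i,j)$ and $(i',j)$ are small. Then the expression in parentheses in \eqref{eq:diff} has modulus at most
\[
n^{-97\theta}g\le n^{-45\theta}\|x^{ii'}\|_\infty\le t(x^{ii'})/n.
\]
By Proposition \ref{prop:joint}, for a given typical $(i,i')$ this happens for at most $\alpha n$ values of $j$. So there are at most $3\alpha n^3$ triples $(i,i',j)$ with both $(i,j)$ and $(i',j)$ small. By Cauchy--Schwarz there are at least $p^2n^3$. Thus $p\le2\sqrt\alpha$ on $\Omega$.

Finally, choose $(i,j)$ uniformly and independently of $M$, and put $M':=M^{ij}$. The pair $(M,M')$ is exchangeable. So with probability at least $1-4\sqrt\alpha-2\P(\Omega^c)\ge1-(\log n)^{-1/3}$ we have both
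\[
\frac{|\det M'|}{|\det M|}>n^{-99\theta}\|M^{-1}\|\qquad\text{and}\qquad\frac{|\det M|}{|\det M'|}>n^{-99\theta}\|(M')^{-1}\| .
\]
Multiplying these and using $\|(M')^{-1}\|\ge\Lambda^{-2}$ gives $\|M^{-1}\|\le n^{199\theta}$.
\end{proof}

\section{Very small singular values for large $d$}\label{sec:dense}

In this section $A=S_n^d/\sqrt d$, $G(w):=(A-w)^{-1}$ and $\rho:=n^{-5}$.

\subsection{Resampling two rows}
Consider the following polynomials in $w$: the determinant of $A-w$, the entries of its adjugate, and the differences of two entries in one row of the adjugate. Call $z$ \emph{regular} for $A$ if it is at distance more than $n^{-3}$ from every root of every nonzero polynomial in this list. There are at most $2n^4$ such roots, so
\begin{equation}\label{eq:irregular}
\mathrm{Area}\{z\text{ not regular}\}\le7n^{-2}.
\end{equation}
If $z$ is regular and $|w-z|\le\rho$, the modulus of each polynomial at $w$ is $1+O(1/n)$ times its modulus at $z$. Hence $\|G(w)\|_\HS$ and $\|G(w)(e_i-e_j)\|$ are within a factor $2$ of their values at $z$.

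Fix $z$ and $m\le d$. For $i\ne j$ and $\sigma\subset[m]$, let $A^\sigma$ be obtained by replacing $\pi_\ell$ with $\pi_\ell\circ(i\,j)$ for all $\ell\in\sigma$. Then
\[
A^\sigma=A+(e_i-e_j)v_\sigma^\T,\qquad v_\sigma:=d^{-1/2}\sum_{\ell\in\sigma}(e_{\pi_\ell(j)}-e_{\pi_\ell(i)}).
\]
Call $(i,j)$ \emph{active} for $A$ if $z$ is regular and $\|G(z)(e_i-e_j)\|\ge\|G(z)\|_\HS/(2\sqrt n)$.

\begin{lem}[Many bounded directions]\label{lem:orbit}
With probability at least $1-n^{-4}$, for every active pair $(i,j)$ at least $n^{-6}2^m$ sets $\sigma\subset[m]$ satisfy
\begin{equation}\label{eq:tame}
\sup_{|w-z|\le\rho}\|G(w)^\T v_\sigma\|\le16\sqrt n .
\end{equation}
\end{lem}

\begin{proof}
Fix $i\ne j$. The operations $\sigma$ partition the tuples $(\pi_1,\dots,\pi_d)$ into orbits of size $2^m$. In each orbit, list the tuples for which $(i,j)$ is active in order of decreasing $\|G(z)\|_\HS$. The probability of occupying a position less than $n^{-6}2^m$ in such a list is at most $n^{-6}$. Discard this event for all pairs $(i,j)$.

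If now $(i,j)$ is active for $A$, there are at least $n^{-6}2^m$ sets $\sigma$ such that it is active for $A^\sigma$ and $\|G^\sigma(z)\|_\HS\ge\|G(z)\|_\HS$. Here $G^\sigma$ is the resolvent of $A^\sigma$. For such $\sigma$ and $|w-z|\le\rho$, the identity $G-G^\sigma=G^\sigma(e_i-e_j)v_\sigma^\T G$ gives
\[
\frac{\|G^\sigma(z)\|_\HS}{4\sqrt n}\,\|G(w)^\T v_\sigma\|\le\|G(w)-G^\sigma(w)\|_\HS\le4\|G^\sigma(z)\|_\HS.\qedhere
\]
\end{proof}

\subsection{Reduction to a subspace}
The next lemma is deterministic.

\begin{lem}\label{lem:subspace}
Let $N,K\ge1$ satisfy $\|A\|+|z|+\rho\le N$ and $4NK\tau\le1$. Suppose $A$ has no eigenvalue in the disk $|w-z|\le\rho$. Let $\Pi$ be the orthogonal projection onto a subspace $V$, and suppose $\|(1-\Pi)G(w)\|\le K$ on that disk. Then
\[
D_A(z)\le\dim V\cdot\log(N/\rho).
\]
\end{lem}

\begin{proof}
Let $A_V:=\Pi A|_V$. From $\Pi(A-w)G(w)=\Pi$ we get
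\[
(A_V-w)\,\Pi G(w)=\Pi-\Pi A(1-\Pi)G(w),
\]
and the right side has norm at most $2NK$. Suppose $w$ is not an eigenvalue of $A_V$. Let $\kappa_j$ be the $j$th singular value of $(A_V-w)^{-1}$, with $\kappa_j=0$ for $j>\dim V$. Then $s_j(G(w))\le2NK\kappa_j+K$, so $\tau s_j(G(w))\le\max\{1,\kappa_j\}$. Since $\|A_V-w\|\le N$,
\[
D_A(w)\le\sum_j\log_+\kappa_j\le\dim V\cdot\log N-\log|\det(A_V-w)| .
\]
The average of $\log|\det(A_V-w)|$ over the circle $|w-z|=\rho$ is at least $\dim V\cdot\log\rho$. Moreover
\[
D_A(w)=\max_{0\le r\le n}\log\|{\wedge}^r(\tau G(w))\|
\]
is subharmonic near the disk, because $G$ is holomorphic there. So $D_A(z)$ is at most the average of $D_A$ over the circle.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dense}}
By \eqref{eq:irregular} and Fubini's theorem, it suffices to show that for each $|z|\le R$,
\begin{equation}\label{eq:goal}
\P\big(z\text{ is regular and }D_A(z)>n(\log n)^{-\eps/3}\big)\le2n^{-4}.
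\end{equation}
Suppose $z$ is regular and $D_A(z)>0$, so that $\|G(z)\|>1/\tau$. Since $G(z)\un=\un/(\sqrt d-z)$ and $|\sqrt d-z|\ge1$,
\[
\sum_{i<j}\|G(z)(e_i-e_j)\|^2=n\|G(z)\|_\HS^2-\|G(z)\un\|^2\ge\frac n2\|G(z)\|_\HS^2 .
\]
Thus $\|G(z)(e_{j_1}-e_{j_2})\|\ge\|G(z)\|_\HS/\sqrt n$ for some $j_1,j_2$. By the triangle inequality, for \emph{every} row $i$ one of the pairs $(i,j_1)$, $(i,j_2)$ is active.

\emph{Case 1: $d\ge n^{16}$.} Take $m=d$. By Chernoff's bound, with probability at least $1-n^{-4}$, for all $i\ne j$ and $a\ne b$ at least $d/(2n^2)$ indices $\ell$ have $(\pi_\ell(j),\pi_\ell(i))=(a,b)$. Assume this and the conclusion of Lemma \ref{lem:orbit}.

Choose unit vectors $u,u'$ with $G(z)u'=\|G(z)\|u$. The matrix $G(z)$ preserves $\C\un$ and $\un^\perp$, and has norm at most $1$ on $\C\un$. So $u\perp\un$, and $|u_a-u_b|\ge n^{-1/2}$ for some $a,b$. Fix an active pair. Any $\sigma$ satisfying \eqref{eq:tame} has $|v_\sigma^\T u|\le16\sqrt n\,\tau$.

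Choose $\sigma$ uniformly, and condition on its elements outside the indices found above. Then $v_\sigma^\T u$ is a constant plus $(u_a-u_b)/\sqrt d$ times a binomial variable whose atoms have mass at most $2n/\sqrt d$. Hence \eqref{eq:tame} has probability at most
\[
\frac{2n}{\sqrt d}\,\big(1+32n\tau\sqrt d\big)<n^{-6}.
\]
This contradicts Lemma \ref{lem:orbit}, and proves \eqref{eq:goal} in this case.

\emph{Case 2: $d<n^{16}$.} Take $m=\fl{(\log n)^{2+\eps}}$, and let $\mathcal I$ be the set of the first $\lceil n(\log n)^{-2-\eps/2}\rceil$ rows. Let $J_0$ be the set of columns that are not of the form $\pi_\ell(i)$ with $i\in\mathcal I$ and $\ell\le m$. Then $\E|J_0|\le n\exp(-\frac12(\log n)^{\eps/2})$. By \eqref{eq:azuma}, $|J_0|\le n/\log^2n$ with probability at least $1-n^{-4}$. Assume this and the conclusion of Lemma \ref{lem:orbit}.

For $i\in\mathcal I$, choose $j\in\{j_1,j_2\}$ with $(i,j)$ active. Let $p$ be the dimension of the span of the indicator vectors $\un_\sigma\in\R^m$ of the sets satisfying \eqref{eq:tame}. A subspace of dimension $p$ contains at most $2^p$ vectors of $\{0,1\}^m$ \cite{Odl}, so $m-p\le9\log n$. Choose $p$ of these vectors, and a set $T_i\subset[m]$ of size $p$, such that their restrictions to $T_i$ are linearly independent.

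By Cramer's rule, for each $\ell\in T_i$ there is a combination $\sum c_\sigma\un_\sigma$ of these $p$ vectors that agrees with $e_\ell$ on $T_i$ and has $\sum|c_\sigma|\le m!$. The vector $\phi:=-\sqrt d\sum c_\sigma v_\sigma$ then equals $e_{\pi_\ell(i)}$ plus a vector supported on
\[
J:=J_0\cup\{\pi_{\ell'}(j_1),\pi_{\ell'}(j_2):\ell'\le m\}\cup\{\pi_{\ell'}(i'):i'\in\mathcal I,\ \ell'\in[m]\setminus T_{i'}\}.
\]
We have $|J|\le10n(\log n)^{-1-\eps/2}$. Every column $a\notin J$ equals $\pi_\ell(i)$ for some $i\in\mathcal I$ and $\ell\in T_i$. So for every $a\notin J$ we obtain a vector $\phi_a$ such that $\phi_a-e_a$ is supported on $J$ and
\[
\sup_{|w-z|\le\rho}\|G(w)^\T\phi_a\|\le16\sqrt{nd}\;m! .
\]

Let $V:=\{x:\phi_a^\T x=0\text{ for all }a\notin J\}$, which has dimension $|J|$. For any $x$, the vector $x-\sum_{a\notin J}(\phi_a^\T x)e_a$ lies in $V$. Therefore, on the disk,
\[
\|(1-\Pi)G(w)\|\le16n\sqrt d\;m!\le\exp(\log^4n).
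\]
Lemma \ref{lem:subspace} with $N=n^9$ gives $D_A(z)\le140\,n(\log n)^{-\eps/2}$. This proves \eqref{eq:goal}.\qed

\section{Control on the remaining singular values}\label{sec:moderate}

Here constants may depend on $R$, and $R^{-1}\le|z|\le R$. For $\eta>0$ let $h_\eta(s):=\frac12\log(s^2+\eta^2)$, which is $(2\eta)^{-1}$-Lipschitz. Define
\[
F_\eta(B):=\frac1n\sum_jh_\eta(s_j(B-z)),\qquad U_\eta:=\tr h_\eta(|\mathsf x-z|).
\]

\begin{lem}[The free model]\label{lem:free}
We have $0\le U_\eta-U(z)\le\eta/(2|z|)$.
\end{lem}

\begin{proof}
The operator $|\mathsf x-z|$ has the same law as $|\mathsf x-zu_0|$, where $u_0$ is a further free Haar unitary. By \cite[Proposition 3.5]{HL}, its symmetrized law $\nu$ is the free additive convolution of a symmetric measure with $\frac12(\delta_{|z|}+\delta_{-|z|})$.

By subordination \cite{Bia}, the Cauchy transform of $\nu$ is that of this two-point measure, composed with an analytic self-map of the upper half-plane. By uniqueness and symmetry, this map preserves the imaginary axis. So for some $y>0$,
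\[
\partial_\eta U_\eta=\int\frac{\eta\,d\nu(s)}{s^2+\eta^2}=\frac y{y^2+|z|^2}\le\frac1{2|z|}.
\]
Now integrate in $\eta$.
\end{proof}

\begin{lem}[Comparison of expectations]\label{lem:mean}
For $n^{-1/40}\le\eta\le1$, we have $|\E F_\eta(B)-U_\eta|\le Cn^{-1/10}\eta^{-3}$, uniformly in $d$.
\end{lem}

\begin{proof}
Write $\mathcal H(W):=\left(\begin{smallmatrix}0&W\\W^*&0\end{smallmatrix}\right)$, and suppose first that $d\le d_0:=\fl{n^{1/5}}$. We use the master inequality of Chen, Garza-Vargas, Tropp and van Handel \cite[Theorem 6.1]{CGTV}, to first order, for the linear polynomial $\mathcal H(\mathsf x-z)$. It states that every real polynomial $h$ of degree at most $q$ satisfies
\[
\Big|\frac1{2n}\E\operatorname{Tr}h\big(\mathcal H((A-z)|_{\un^\perp})\big)-(\tr_2\otimes\tr)\,h(\mathcal H(\mathsf x-z))\Big|\le\frac{(4q(1+\log d))^4}n\,\sup_{[-K,K]}|h|.
\]
Here $K$ is any bound on the norm of the polynomial at arbitrary unitaries, so we may take $K=\sqrt d+R$. Let $q=d_0$. By Jackson's theorem, $h_\eta$ is within $CK/(q\eta)$ of such a polynomial on $[-K,K]$. The one remaining singular value $|z|$ of $B-z$ contributes $O(1/n)$. Thus
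\begin{equation}\label{eq:smalld}
|\E F_\eta(B)-U_\eta|\le Cn^{-1/10}\eta^{-1}+Cn^{-1/5}\log^5n .
\end{equation}
This settles setting (W), and setting (E) for $d\le d_0$.

For larger $d$ we use Lindeberg's replacement method; compare \cite{BvH}. We now indicate the number of summands by a superscript. Let $\mathcal G$ have i.i.d.\ standard real Gaussian entries, and put $\Gamma:=Q\mathcal GQ/\sqrt{n-1}$. The matrices $\Gamma$ and $QP_\ell Q$ are centered. For both, the covariance of the entries $(a,b)$ and $(a',b')$ is $Q_{aa'}Q_{bb'}/(n-1)$. Both have operator norms with bounded third moment.

Since $F_\eta(W)=\frac1{2n}\log|\det(\mathcal H(W-z)-\ii\eta)|$, the third derivative of $F_\eta$ in a direction $W'$ is at most $2\|W'\|^3\eta^{-3}$ in modulus. Replace the $d$ summands of $B$, one at a time, by independent copies of $\Gamma/\sqrt d$. Taylor's formula gives $|\E F_\eta(B^d)-\E F_\eta(\Gamma)|\le Cd^{-1/2}\eta^{-3}$. Hence, for all $n\ge2$ and all $d\ge d'$,
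\[
|\E F_\eta(B^d)-\E F_\eta(B^{d'})|\le C(d')^{-1/2}\eta^{-3}.
\]
Letting $n\to\infty$ with $d,d',\eta$ fixed and using \eqref{eq:smalld}, we get the same bound for $|U_\eta^d-U_\eta^{d'}|$. Now take $d'=d_0$ and apply \eqref{eq:smalld} once more.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moderate}]
Composing $\pi_\ell$ with a transposition changes $B$ by a matrix of trace norm $2|a_\ell|$. By Mirsky's inequality, it changes $F_\eta(B)$ by at most $|a_\ell|/(n\eta)$. So \eqref{eq:azuma} gives, for every $z\in\C$,
\begin{equation}\label{eq:conc}
\P(|F_\eta(B)-\E F_\eta(B)|\ge t)\le2\exp(-nt^2\eta^2/2).
\end{equation}
Take $t=\eta=n^{-1/40}$. By Lemmas \ref{lem:free} and \ref{lem:mean}, with probability at least $1-e^{-\sqrt n}$ both $F_\eta(B)$ and $F_{2\eta}(B)$ are within $C\eta$ of $U(z)$. For all $s\ge0$,
\[
0\le h_\eta(s)-\log\max\{s,\tau\}\le4\log^5n\cdot\big(h_{2\eta}(s)-h_\eta(s)\big).
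\]
Indeed, for $s\ge\eta$ the middle term is at most $h_{2\eta}(s)-h_\eta(s)$. For $s<\eta$ it is at most $\log^5n$, while $h_{2\eta}(s)-h_\eta(s)\ge\frac12\log\frac52$. Averaging over the singular values bounds the error in the theorem by $C\eta\log^5n\le n^{-1/50}$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:weights}}\label{sec:proof}

We now show the dependence on $n$. Let $V_n(z):=\frac1n\log|\det(B_n-z)|$. Let $U^{(n)}$ be the potential $U$ for the weights used at size $n$, and $\mu^{(n)}:=\frac1{2\pi}\Delta U^{(n)}$. The spectra of $A_n$ and $B_n$ differ in at most one eigenvalue, so it suffices to treat $B_n$. We use the following deterministic form of Girko's method.

\begin{lem}\label{lem:girko}
Suppose $\frac1n\sum_j\log(1+s_j(B_n)^2)$ is bounded, and $V_n-U^{(n)}\to0$ in Lebesgue measure on every annulus $R^{-1}\le|z|\le R$. Then $L_{B_n}-\mu^{(n)}\to0$ weakly.
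\end{lem}

\begin{proof}
The measures $\mu^{(n)}$ live on the unit disk. So every subsequence has a further subsequence along which $\mu^{(n)}$ converges weakly to a probability measure $\mu$, and $U^{(n)}$ converges in $L^1_{\rm loc}$ to the potential of $\mu$.

By Weyl's inequality, $V_n(z)\le\frac1n\sum_j\log(|z|+s_j(B_n))$. Thus the subharmonic functions $V_n$ are locally uniformly bounded above. Such a sequence either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Hor}. Our hypothesis excludes the first alternative and identifies the limit as the potential of $\mu$. Taking Laplacians gives $L_{B_n}\to\mu$ vaguely, and hence weakly.
\end{proof}

Since $\E\|B_n\|_\HS^2\le n$, Jensen's inequality gives $\E F_1(B_n)\le\frac12\log2$ at $z=0$. By \eqref{eq:conc} and the Borel--Cantelli lemma, the first hypothesis of Lemma \ref{lem:girko} holds almost surely. It remains to check the second.

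\begin{proof}[Proof of Theorem \ref{thm:main}]
For (b) we may assume $\eps\le1$. By \eqref{eq:split} and Theorems \ref{thm:dense} and \ref{thm:moderate}, the set
\[
\big\{R^{-1}\le|z|\le R:\ |V_n(z)-U^{(n)}(z)|>2(\log n)^{-\eps/3}\big\}
\]
has expected area $O(n^{-2})$. This is summable, so the area tends to zero almost surely, for every integer $R$. Lemma \ref{lem:girko} proves (b).

For (a), the values of $n$ with $d(n)\ge\log^3n$ are covered by the argument just given. So assume $d\le\log^3n$, and fix $z\notin\{0,\sqrt2,\sqrt3,\dots\}$. Use \eqref{eq:shift} and Theorem \ref{thm:ssv} with $k=d+1$, $\Lambda=\log^4n$ and weights $1,\dots,1,-z\sqrt d$. With probability tending to one,
\[
s_n(A_n-z)\ge d^{-1/2}n^{-800\log\log n}>\tau,
\]
and then $D_{A_n}(z)=0$. By \eqref{eq:split} and Theorem \ref{thm:moderate}, $V_n(z)-U^{(n)}(z)\to0$ in probability.

By Fubini's theorem, every subsequence has a further subsequence along which the second hypothesis of Lemma \ref{lem:girko} holds almost surely. Hence $L_{B_n}-\mu_d\to0$ weakly in probability. The last assertion of (a) follows because $\mu_d$ tends to the circular law as $d\to\infty$ and differs from it for each finite $d$.
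\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weights}]
Fix $z\notin\{0,\sum_\ell a_\ell\}$. Theorem \ref{thm:ssv} applies to \eqref{eq:shift} with $k=d+1$, weights $a_1,\dots,a_d,-z$ and a constant $\Lambda$. So $D_{A_n}(z)=0$ with probability tending to one. We conclude from Theorem \ref{thm:moderate} and Lemma \ref{lem:girko} as above.
\end{proof}

\end{document}
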